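\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Xb}{\overline{X}}
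\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Hasse principle for Mukai varieties]{The Hasse principle for Gushel--Mukai varieties\\ and Mukai varieties of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G12 (11G35, 14G05, 14J45)}

\begin{document}
\begin{abstract}
We prove that every smooth Gushel--Mukai variety of dimension at least
four over a number field satisfies the Hasse principle and weak
approximation. The same holds for Mukai varieties of genus $7$, $9$ or
$10$ and dimension at least four, and for those of genus $8$ and dimension
at least six. The results are unconditional. In genus $7$ we show that,
over any field of characteristic zero, every section of the split spinor
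tenfold by six hyperplanes has a rational point.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field and let $X$ be a smooth, projective,
geometrically integral $k$-variety of dimension $n\geq4$. Put
$\Xb=X\times_k\kb$. We call $X$ a \emph{Mukai variety} of genus $g\geq6$ if
\[
 \Pic(\Xb)=\ZZ H,\qquad -K_X=(n-2)H,\qquad H^n=2g-2,
\]
for an ample class $H$. These are the Fano varieties of Picard rank one and
coindex three which are not weighted complete intersections. They were
classified over $\kb$ by Mukai \cite{mukai}, and a complete proof is given
by Bayer, Kuznetsov and Macr\`i \cite[Theorem~1.1]{bkm}. When $g=6$ we have
$n\leq6$, and $\Xb$ is the intersection of a cone over
$\Gr(2,5)\subset\PP^9$ with a linear space and a quadric. In this case $X$
is called a \emph{Gushel--Mukai variety}. Otherwise $7\leq g\leq10$, and
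$\Xb$ is a transverse linear section of the homogeneous space $M_g$, where
\begin{equation}\label{eq:models}
\begin{aligned}
 M_7&=\OGr_+(5,10)\subset\PP^{15},&\qquad M_8&=\Gr(2,6)\subset\PP^{14},\\
 M_9&=\LGr(3,6)\subset\PP^{13},& M_{10}&=G_2/P_2\subset\PP^{13}.
\end{aligned}
\end{equation}
These spaces have dimensions $10$, $8$, $6$ and $5$, respectively.

The Brauer group of a Mukai variety consists of constant classes. The
conjecture of Colliot-Th\'el\`ene \cite{bud} on rationally connected
varieties thus asserts that $X(k)$ is dense in $X(\A_k)$. Our main result
establishes this in genus $6$.

\begin{theorem}\label{thm:gm}
Let $X$ be a Gushel--Mukai variety of dimension $n\geq4$ over a number
field $k$. Then $X$ satisfies the Hasse principle and weak approximation.
\end{theorem}

No generality is assumed, and the theorem includes the special
Gushel--Mukai varieties, which are double covers of linear sections of
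$\Gr(2,5)$. Local points need not exist. For example, a general positive
definite quadratic form in the Pl\"ucker coordinates, together with a
general linear form, cuts out a smooth fourfold over $\QQ$ without real
points. In dimension six only the real places can obstruct.

\begin{corollary}\label{cor:six}
A Gushel--Mukai sixfold $X\subset\PP^{10}_k$ of degree $10$ has a $k$-point
if and only if $X(k_v)\ne\varnothing$ for all real places $v$.
\end{corollary}

The essential case of Theorem~\ref{thm:gm} is $n=4$. Gushel--Mukai
fourfolds have $24$ moduli and are close analogues of cubic fourfolds.
Benedetti, Manivel and Perrin \cite{bmp} have shown that the very general
one over $\CC$ is irrational. To our knowledge, neither the Hasse principle
nor weak approximation was previously known for this family. The closest
arithmetic precedent is Salberger's theorem that a smooth intersection of
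two quadrics in $\PP^N$, with $N\geq5$, satisfies the Hasse principle if it
contains a conic; see Harari \cite[Proposition~5.2.6]{harari}. We use the
same two tools, namely the arithmetic of conic bundle surfaces with four
degenerate fibres \cite{ct4,css,sal,ss} and Harari's fibration theorem
\cite{harari}. For Gushel--Mukai fourfolds we shall see that the required
conics are always present over the ground field.

\medskip

We next turn to higher genus.

\begin{theorem}\label{thm:mukai}
Let $X$ be a Mukai variety of genus $g\geq7$ and dimension $n\geq4$ over a
number field $k$. If $g=8$, assume that $n\geq6$. Then $X$ satisfies the
Hasse principle and weak approximation.
\end{theorem}

Kuznetsov and Prokhorov \cite[Theorem~1.2]{kp} proved that a Mukai variety
with $g\geq7$, $n\geq4$ and $(g,n)\ne(9,4)$ is rational over the ground
field once it has a rational point. Combining this with
Theorem~\ref{thm:mukai} gives a local criterion for rationality.

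\begin{corollary}\label{cor:rational}
Let $X$ be as in Theorem~\ref{thm:mukai}, with $(g,n)\ne(9,4)$. Then $X$
is $k$-rational if and only if $X(\A_k)\ne\varnothing$.
\end{corollary}

For forms of $M_g$ itself, the Hasse principle is due to Harder
\cite{harder}. Some sections of small codimension follow easily, because
they meet a linear space contained in $M_g$. The cases of
Theorem~\ref{thm:mukai} that need a further argument are reduced to
$(g,n)=(7,4)$, $(8,6)$ and $(9,4)$. For the first of these we prove a
statement over arbitrary fields of characteristic zero. It is a counterpart
to the theorem of Enriques and Swinnerton-Dyer \cite{sd} that a quintic del
Pezzo surface always has a rational point.

\begin{theorem}\label{thm:spinor}
Let $K$ be a field of characteristic zero and let $M_7\subset\PP^{15}_K$ be
the split spinor tenfold. Then every linear subspace
$\PP^9_K\subset\PP^{15}_K$ contains a $K$-point of $M_7$.
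\end{theorem}

\begin{corollary}\label{cor:seven}
Let $X\subset\PP^{n+5}_k$ be a Mukai variety of genus $7$, degree $12$ and
dimension $n\geq4$ over a number field. Then $X$ is $k$-rational if and only
if $X(k_v)\ne\varnothing$ for all real places $v$.
\end{corollary}

The embedding of such varieties in $M_7$ over non-closed fields, and their
integral models, have been studied by Ito, Kanemitsu, Takamatsu and Tanaka
\cite{iktt}.

There are twenty pairs $(g,n)$ with $n\geq4$, and Theorems~\ref{thm:gm}
and~\ref{thm:mukai} settle Colliot-Th\'el\`ene's conjecture for eighteen of
them. We do not settle it for $(g,n)=(8,4)$ or $(8,5)$ when the ambient form
of $\Gr(2,6)$ is not split; see Remark~\ref{rem:eight}. We make no claim
about threefolds.

\medskip

Let us outline the proof of Theorem~\ref{thm:gm}. Taking hyperplane
sections reduces us to a fourfold $X$. A point of $X$ determines a
two-dimensional subspace $U$ of a five-dimensional vector space $V$. All
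these subspaces are isotropic for an alternating form of rank four, which
is defined over $k$. If $v_0$ spans its kernel, then
\[
 U\longmapsto (U+kv_0)/kv_0
\]
defines a rational map from $X$ to the split quadric threefold
$\LGr(2,V/kv_0)$. For a general complex fourfold, this is known to be a
conic bundle with quartic discriminant, by work of Bernardara, Fatighenti,
Manivel and Tanturri \cite{bfmt}; see also \cite{nodal}. It is the
restriction of the second quadric fibration of Debarre and Kuznetsov
\cite[Section~4]{dk1} to their isotropic locus. In Section~\ref{sec:gm} we
check directly that its generic fibre is a smooth conic for every smooth
$X$. The lines on the quadric are parametrised by $\PP^3_k$, and above a
general line lies a conic bundle surface with at most four degenerate
fibres. The lines inside the discriminant have codimension at least two in
$\PP^3$, which is what the fibration method requires. This step is carried
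out in Section~\ref{sec:conic}, in a form that also covers genus $9$. The
varieties of higher genus are treated in Section~\ref{sec:higher}.

\section{Conic bundles}\label{sec:conic}

\subsection{Fibrations over projective space}

Let $Y$ be a smooth, quasi-projective, geometrically integral variety over a
number field $k$, and let $Y^c$ be a smooth projective model. We call $Y$
rationally connected if $Y^c$ is so over $\kb$. We say that $Y$ \emph{has
property} (BM) if it is rationally connected and $Y^c(k)$ is dense in
$Y^c(\A_k)^{\Br}$. The quotient $\Br(Y^c)/\Br(k)$ is finite for a rationally
connected variety, so this property does not depend on the model
\cite[Proposition~6.1]{cps}. It is also unchanged on replacing $Y$ by
$Y\times\PP^r$, since $\Br(Y^c\times\PP^r)=\Br(Y^c)$.

The next proposition collects our two main arithmetic inputs.

\begin{proposition}\label{prop:inputs}
Let $k$ be a number field.
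\begin{enumerate}
\item A conic bundle surface over $\PP^1_k$ with at most four singular
geometric fibres has property \textup{(BM)}.
\item Let $f:Y\to\PP^1_k$ be a smooth surjective morphism with
geometrically integral fibres and rationally connected generic fibre. If
$Y_t$ has property \textup{(BM)} for all but finitely many $t\in\PP^1(k)$,
then so does $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is classical for at most three singular fibres. For four it is
due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{css} in the
case of Ch\^atelet surfaces, and otherwise to Colliot-Th\'el\`ene
\cite{ct4}, Salberger \cite{sal} and Salberger--Skorobogatov \cite{ss}. A
summary is given in the introduction of \cite{bms}.

Part (2) is \cite[Th\'eor\`eme~4.2.1]{harari}. That theorem requires a
smooth projective model of the geometric generic fibre to have torsion-free
Picard group and finite Brauer group, which follows from rational
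connectedness. It also requires a smooth $\kb(t)$-point on the generic
fibre. Such points exist by \cite{ghs}, and are Zariski dense by
\cite[Theorem~IV.6.10]{kollar}.
\end{proof}

The extension of part (2) to a base of higher dimension is well known. We
include the short deduction in the form that we need.

\begin{lemma}\label{lem:fibration}
Let $f:Y\to\PP^m_k$ be a smooth morphism whose nonempty fibres are
geometrically integral and whose generic fibre is rationally connected.
Suppose that $Z=\PP^m\setminus f(Y)$ has codimension at least two, and that
$Y_t$ has property \textup{(BM)} for every $k$-point $t$ of some dense open
subset of $\PP^m$. Then $Y$ has property \textup{(BM)}.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being
Proposition~\ref{prop:inputs}(2). For $m\geq2$, choose a linear subspace
$\Lambda\subset\PP^m_k$ of codimension two which contains no geometric
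component of $Z$. Let $(\Pi_s)_{s\in\PP^1}$ be the pencil of hyperplanes
through $\Lambda$. The induced morphism
\[
 f^{-1}(\PP^m\setminus\Lambda)\longrightarrow\PP^1
\]
is smooth. Its fibres $f^{-1}(\Pi_s\setminus\Lambda)$ are nonempty, because
$Z$ contains no hyperplane. Each maps smoothly onto a dense open subset of
$\Pi_s$ with geometrically integral fibres, and is therefore geometrically
integral. The generic one is rationally connected by \cite{ghs}.

A given geometric component of $Z$ lies in at most one $\Pi_s$. Hence, for
all but finitely many $s\in\PP^1(k)$, the set $Z\cap\Pi_s$ has codimension
at least two in $\Pi_s$, and the induction hypothesis applies to
$f^{-1}(\Pi_s)\to\Pi_s$. We conclude by Proposition~\ref{prop:inputs}(2).
\end{proof}

\subsection{Restriction to lines}\label{sec:lines}

Let $B$ be either $\PP^N_k$ with $N\geq2$, or the quadric threefold
$\LGr(2,4)$ of Lagrangian planes in a four-dimensional symplectic $k$-vector
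space. Suppose that we are given vector bundles $\cF,\cG$ and a line bundle
$\cL$ on $B$, with $\rank\cF=\rank\cG+3$, together with a linear map and a
quadratic form
\[
 \varphi:\cF\longrightarrow\cG,\qquad q:\cF\longrightarrow\cL.
\]
Let $B^\circ\subset B$ be the open set of points $b$ for which $\varphi_b$
is surjective and $q$ is nonsingular on $\ker\varphi_b$. The equation $q=0$
in $\PP(\ker\varphi)$ defines a smooth family of conics $Y\to B^\circ$. Put
\begin{equation}\label{eq:delta}
 \delta=2\deg\cG-2\deg\cF+3\deg\cL,
\end{equation}
where degrees are taken on a line in $B$.

\begin{proposition}\label{prop:conic}
If $B^\circ\ne\varnothing$ and $\delta\leq4$, then $Y$ has property
\textup{(BM)}.
\end{proposition}

\begin{proof}
Let $\ell\subset B$ be a line over $k$ which meets $B^\circ$, and let
$\cK=\ker(\varphi|_\ell)$. This is a subbundle of $\cF|_\ell$ of rank three.
The image of $\varphi|_\ell$ is a subsheaf of $\cG|_\ell$ of full rank, so
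\[
 \deg\cK\geq\deg\cF-\deg\cG.
\]
The determinant of $q|_\cK$ is a nonzero section of
$(\det\cK)^{-2}\otimes\cL^3|_\ell$, and thus has at most $\delta$ zeros. The
surface $\{q=0\}\subset\PP(\cK)$ is smooth over $\ell$ away from these
zeros, and it agrees with $Y$ over $\ell\cap B^\circ$. By
Proposition~\ref{prop:inputs}(1), the restriction of $Y$ to
$\ell\cap B^\circ$ has property (BM).

We now choose a family of lines $(\ell_t)_{t\in\PP^m}$ in $B$. Let
$\widetilde B\subset B\times\PP^m$ be its total space, and let
$Z\subset\PP^m$ be the closed set of $t$ with
$\ell_t\cap B^\circ=\varnothing$.

If $B=\PP^N$, take the lines through a fixed point of $B^\circ(k)$. Then
$\widetilde B\to B$ is birational and $Z$ is empty. If $B=\LGr(2,4)$, take
$m=3$ and let $\ell_t$ consist of the Lagrangian planes containing $t$. Then
$\widetilde B\to B$ is the projectivisation of the tautological bundle. A
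geometric point of $B^\circ$ corresponds to a line in $\PP^3$ which is
disjoint from $Z$, so $\dim Z\leq1$.

In both cases the morphism $Y\times_B\widetilde B\to\PP^m$ is smooth with
image $\PP^m\setminus Z$. Its fibre over $t$ is the restriction of $Y$ to
$\ell_t\cap B^\circ$, which is geometrically integral and geometrically
rational for $t\notin Z$. Lemma~\ref{lem:fibration} shows that
$Y\times_B\widetilde B$ has property (BM). This variety is birational to $Y$
or to $Y\times\PP^1$, and the result follows.
\end{proof}

\subsection{Two reductions}

We finish this section with two observations that apply in every genus.

\begin{lemma}\label{lem:brauer}
Let $X$ be a Mukai variety of dimension $n\geq4$ over a number field $k$.
Then $\Br(k)\to\Br(X)$ is surjective. If $X(\A_k)\ne\varnothing$, then $H$
is the class of a line bundle on $X$.
\end{lemma}

\begin{proof}
The group $H^3(X(\CC),\ZZ)$ is torsion-free. For $g=6$ this is
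\cite[Proposition~3.4]{dk2}, and for $g\geq7$ it follows from the Lefschetz
hyperplane theorem. As $H^2(X,\cO_X)=0$, we obtain $\Br(\Xb)=0$. The Galois
group fixes the ample generator $H$, so $H^1(k,\Pic(\Xb))=0$. The
Hochschild--Serre spectral sequence therefore gives an exact sequence
\[
 0\longrightarrow\Pic(X)\longrightarrow\ZZ H\longrightarrow\Br(k)
 \longrightarrow\Br(X)\longrightarrow0.
\]
The image of $H$ in $\Br(k)$ vanishes over any field in which $X$ has a
point. If $X(\A_k)\ne\varnothing$, it is everywhere locally trivial, and
hence zero.
\end{proof}

Thus a Mukai variety has property (BM) exactly when it satisfies the Hasse
principle and weak approximation.

\begin{lemma}\label{lem:induction}
Let $n\geq5$. If every Mukai variety of genus $g$ and dimension $n-1$ over
$k$ has property \textup{(BM)}, then the same is true in dimension $n$.
\end{lemma}

\begin{proof}
Let $X$ have dimension $n$. We may suppose that $X(\A_k)\ne\varnothing$, so
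that the very ample class $H$ is defined over $k$. Choose a pencil in $|H|$
over $k$ containing a smooth member. Every member is geometrically integral,
because $H$ generates $\Pic(\Xb)$. By adjunction and the Lefschetz theorem,
the smooth members are Mukai varieties of genus $g$. Now apply
Proposition~\ref{prop:inputs}(2) to the open subset of $X$ on which the
pencil defines a smooth morphism to $\PP^1$.
\end{proof}

\section{Gushel--Mukai varieties}\label{sec:gm}

\subsection{The equations}

Let $X$ be a Gushel--Mukai variety over a number field $k$, and suppose that
$H$ is defined over $k$. By \cite[Definition~2.1, Corollary~2.4 and
Theorem~2.16]{dk1}, the description of $\Xb$ in the introduction holds over
$k$. That is, there are $k$-vector spaces $V$ and $W$ of dimensions $5$ and
$n+5$, a linear map $\mu:W\to\Lambda^2V$ and a quadratic form $q$ on $W$ such
that
\begin{equation}\label{eq:gm}
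 X=\{[w]\in\PP(W):\mu(w)\wedge\mu(w)=0,\ q(w)=0\},
\end{equation}
with $H$ the hyperplane class. The map $\mu$ need not be injective.

Until Section~\ref{sec:gm-end} we assume that $n=4$. The fourfold $\Xb$ has
degree $10$, and each of its prime divisors has degree divisible by $10$.
B\'ezout's theorem gives the following consequence.

\begin{lemma}\label{lem:small}
A closed subset of $\Xb$ which is cut out in a linear subspace of $\PP(W)$
by at most two quadratic equations has dimension at most two.
\end{lemma}

Since $\dim W=9$ and $\dim\Lambda^2V=10$, there is a nonzero alternating
form $\omega$ on $V$, defined over $k$, which vanishes on $\mu(W)$.

\begin{lemma}\label{lem:rank}
The form $\omega$ has rank four.
\end{lemma}

\begin{proof}
Otherwise $\omega=\lambda_1\wedge\lambda_2$ for independent linear forms
$\lambda_1,\lambda_2$ on $V$. For a nonzero $\lambda$ in their span over
$\kb$, put
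\[
 X_\lambda=\{[w]\in\Xb:\mu(w)\in\Lambda^2(\ker\lambda)\}.
\]
On $\Lambda^2(\ker\lambda)$ the condition $\xi\wedge\xi=0$ is a single
quadratic equation. Thus $\dim X_\lambda\leq2$ by Lemma~\ref{lem:small}.

Given $[w]\in X(\kb)$, write $\mu(w)=u\wedge u'$. The equation
$\omega(u,u')=0$ says that some nonzero combination of $\lambda_1,\lambda_2$
vanishes on both $u$ and $u'$. Hence the one-parameter family of sets
$X_\lambda$ covers the fourfold $\Xb$, which is impossible.
\end{proof}

Let $v_0\in V$ span the kernel of $\omega$, and put
\[
 \Sigma=\{[w]\in X:v_0\wedge\mu(w)=0\}.
\]
The linear condition $v_0\wedge\mu(w)=0$ means that $\mu(w)\in v_0\wedge V$,
and it implies that $\mu(w)\wedge\mu(w)=0$. Thus $\Sigma$ is the zero set of
$q$ in a linear subspace, and $\dim\Sigma\leq2$ by Lemma~\ref{lem:small}.

\begin{lemma}\label{lem:lines}
The lines on $\Xb$ which meet $\Sigma$ are contained in a proper closed
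subset of $\Xb$.
\end{lemma}

\begin{proof}
In characteristic zero, the lines that are not free lie in a proper closed
subset \cite[Proposition~II.3.10]{kollar}. The normal bundle of a free line
is globally generated, and it has degree zero because $-K_X=2H$. It is
therefore trivial. It follows that the free lines form a smooth scheme of
pure dimension three, and that the universal line over this scheme is
\'etale over $\Xb$. The inverse image of $\Sigma$ in the universal line has
dimension at most two. Thus the free lines meeting $\Sigma$ move in a family
of dimension at most two, and they sweep out a set of dimension at most
three.
\end{proof}

\subsection{A conic bundle over a quadric}

The form $\omega$ induces a symplectic form on $V/kv_0$. Let
$B=\LGr(2,V/kv_0)$, and for $b\in B$ let $V_b\subset V$ be the inverse image
of the corresponding Lagrangian plane. These spaces are the fibres of a
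subbundle $\cV\subset V\otimes\cO_B$ of rank three. Since $V_b$ is isotropic,
$\Lambda^2V_b$ lies in the nine-dimensional space
$N=\ker(\omega:\Lambda^2V\to k)$. In the notation of Section~\ref{sec:lines},
take
\[
 \cF=W\otimes\cO_B,\qquad \cG=(N\otimes\cO_B)/\Lambda^2\cV,\qquad \cL=\cO_B.
\]
Let $\varphi$ be induced by $\mu:W\to N$, and let $q$ be the form in
\eqref{eq:gm}. The bundles $\cF$ and $\cG$ have ranks nine and six. On a line
in $B$, the bundle $\cV$ has degree $-1$, so $\Lambda^2\cV$ has degree $-2$
and $\cG$ has degree $2$. Hence \eqref{eq:delta} gives $\delta=4$.

\begin{proposition}\label{prop:birational}
The set $B^\circ$ is nonempty, and the family of conics $Y\to B^\circ$ has
total space birational to $X$ over $k$.
\end{proposition}

\begin{proof}
For a geometric point $b$ of $B$, put
\[
 W_b=\ker\varphi_b=\mu^{-1}(\Lambda^2V_b),\qquad
 C_b=\{q=0\}\subset\PP(W_b).
\]
Then $\dim W_b\geq3$. Since $\Lambda^4V_b=0$, the equations
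$\mu(w)\wedge\mu(w)=0$ hold identically on $W_b$. Thus $C_b\subset\Xb$, and we
have a morphism $Y\to X$.

If $x=[w]$ lies in $\Xb\setminus\Sigma$, then $\mu(w)=u\wedge u'$, where
$v_0,u,u'$ are linearly independent and $\omega(u,u')=0$. There is
consequently exactly one $b$ with $x\in C_b$, namely the one for which
$V_b=\langle v_0,u,u'\rangle$. This defines a $k$-morphism
$\rho:X\setminus\Sigma\to B$.

For $w\in W_b$, the element $v_0\wedge\mu(w)$ lies in the one-dimensional
space $\Lambda^3V_b$. Hence $C_b\cap\Sigma$ is defined in $C_b$ by one linear
equation, and every line contained in $C_b$ meets $\Sigma$. By
Lemma~\ref{lem:lines}, we may choose $x\in\Xb\setminus\Sigma$ lying on no line
of $\Xb$ that meets $\Sigma$. Put $b=\rho(x)$. Then $C_b$ contains $x$, but
it contains no line through $x$.

Over an algebraically closed field, the zero set of a quadratic form is a
union of lines if the form has at least four variables, or if it is a
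singular form in three variables. Therefore $\dim W_b=3$ and $q|_{W_b}$ is
nonsingular, so that $b\in B^\circ$. Finally, $x\mapsto(\rho(x),x)$
identifies the dense open subset $\rho^{-1}(B^\circ)$ of $X$ with the inverse
image of $X\setminus\Sigma$ in $Y$. As $Y$ is geometrically integral, the
proposition follows.
\end{proof}

\subsection{Completion of the proof}\label{sec:gm-end}

\begin{proof}[Proof of Theorem~\ref{thm:gm}]
By Lemmas~\ref{lem:brauer} and~\ref{lem:induction}, it is enough to show that
a Gushel--Mukai fourfold $X$ has property (BM). There is nothing to prove if
$X(\A_k)$ is empty. Otherwise $H$ is defined over $k$ by
Lemma~\ref{lem:brauer}, and the construction above applies. Since $\delta=4$,
the theorem follows from Propositions~\ref{prop:conic}
and~\ref{prop:birational}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:six}]
Write $X$ as in \eqref{eq:gm}, with $\dim W=11$. For nonzero $u\in V$, the
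space $\mu^{-1}(u\wedge V)$ has dimension at least five, and
$\mu(w)\wedge\mu(w)$ vanishes on it. The restriction of $q$ to this space is
isotropic over every completion of $k$ that is not real. Thus $X$ has points
over all these completions, and Theorem~\ref{thm:gm} applies.
\end{proof}

\section{Higher genus}\label{sec:higher}

\subsection{The ambient homogeneous space}

Let $7\leq g\leq10$, and regard $M_g$ in \eqref{eq:models} as a split
homogeneous space over $k$. By \cite{demazure}, its automorphism group $G$
is the split adjoint group of type $D_5$, $A_5$, $C_3$ or $G_2$,
respectively. Write $M_g\subset\PP(S)$, where $S$ is an irreducible
representation of the simply connected cover of $G$. We use the standard
facts that $M_g$ is cut out by quadrics and that its homogeneous coordinate
ring is Cohen--Macaulay.

\begin{lemma}\label{lem:descent}
Let $X$ be a Mukai variety of genus $g\geq7$ over $k$. There is a twist $M$
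of $M_g$ by a class in $H^1(k,G)$, and an embedding $X\subset M$ over $k$
which is geometrically a transverse linear section.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{bkm}, there is an embedding $\iota:\Xb\to M_g$ over
$\kb$ as a transverse linear section, and it is unique up to the action of
$G(\kb)$. We claim that only the identity of $G(\kb)$ fixes $\iota$. Granting
this, the Galois conjugates of $\iota$ differ from $\iota$ by uniquely
determined elements of $G(\kb)$. These form a cocycle, and $\iota$ descends to
an embedding of $X$ in the corresponding twist.

To prove the claim, work over $\kb$ and write $\iota(\Xb)=M_g\cap\PP(L)$.
Independent linear equations $l_1,\dots,l_c$ for $L$ form a regular sequence
in the coordinate ring $R$ of $M_g$. In particular, $\iota(\Xb)$ spans
$\PP(L)$. Let $I_2$ be the space of quadratic forms vanishing on $M_g$. If
$Q\in I_2$ vanishes on $L$, then $Q=\sum l_im_i$ for linear forms $m_i$. By
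regularity, the relation $\sum l_im_i=0$ in $R$ forces $m_i=\sum_ja_{ij}l_j$
for a constant alternating matrix $(a_{ij})$. Thus $Q=0$.

Now suppose that $\gamma\in G(\kb)$ fixes $\iota(\Xb)$ pointwise. Since this
variety is irreducible and spans $\PP(L)$, we can lift $\gamma$ to an element
of $\GL(S)$ which is the identity on $L$. For each $Q\in I_2$, the form
$Q\circ\gamma-Q$ lies in $I_2$ and vanishes on $L$, so it is zero. Hence
$\gamma$ acts trivially on $\PP(I_2)$. If $\gamma\ne1$, then so does the whole
of the simple adjoint group $G$. Every element of $I_2$ is then invariant
under the simply connected cover, and Schur's lemma gives $\dim I_2\leq1$.
This is impossible, since $M_g$ is not a hypersurface.
\end{proof}

\begin{lemma}\label{lem:split}
Let $X\subset M$ be as in Lemma~\ref{lem:descent}.
\begin{enumerate}
\item If $X(\A_k)\ne\varnothing$, then $M(k)\ne\varnothing$.
\item If $M(k)\ne\varnothing$ and $g\in\{7,9,10\}$, then $M\cong M_g$ over $k$.
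\item If $M(k)\ne\varnothing$ and $g=8$, then there is a quaternion algebra
$D$ over $k$ such that $M$ is the variety of right $D$-submodules of $D^3$ of
dimension four over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Hasse principle for projective homogeneous spaces of
semisimple groups \cite{harder}.

If $M(k)\ne\varnothing$, then the twisting class comes from the parabolic
subgroup of $G$ fixing a $k$-point of $M_g$, and hence from a Levi factor. For
$g=10$ this factor is $\GL_2$, whose $H^1$ is trivial. For $g=7$ and $g=9$ it
is $\GL_r/\mu_2$, with $r=5$ and $r=3$, respectively. The boundary map
\[
 H^1(k,\GL_r/\mu_2)\longrightarrow H^2(k,\mu_2)\subset\Br(k)
\]
factors through $H^1(k,\mathrm{PGL}_r)$. Its image is killed by both $2$ and
$r$, so it is zero. Every class therefore comes from $H^1(k,\GL_r)$ and is
trivial. This proves (2).

When $g=8$, the variety $M$ is the generalised Severi--Brauer variety of
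right ideals of reduced dimension two in a central simple algebra of degree
six. It has a $k$-point only if the index of the algebra divides two, which
gives (3).
\end{proof}

If $M(k)\ne\varnothing$, then the hyperplane class of $M$ is defined over $k$.
In that case $X$ is cut out in $M$ by linear forms over $k$.

\subsection{Linear sections of the spinor tenfold}

In this subsection $K$ is any field of characteristic zero. We shall find a
quadratic point on the given linear section, and then pass a quintic curve of
arithmetic genus one through it. Such curves on sections of $M_7$ were studied
over $\CC$ by Iliev and Markushevich \cite{im}.

\begin{lemma}\label{lem:quintic}
Let $\Pi\cong\PP^4_K$ be a linear subspace of $\PP^9_K$ which contains a
closed point of degree two of $\Gr(2,5)$. Then $\Pi\cap\Gr(2,5)$ has a
$K$-point.
\end{lemma}

\begin{proof}
Let $\ell\subset\Pi$ be the line spanned by the closed point. We may suppose
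that $\ell\not\subset\Gr(2,5)$. As the Grassmannian is cut out by quadrics,
$\ell\cap\Gr(2,5)$ then consists of two reduced geometric points.

The four-dimensional linear spaces containing $\ell$ are parametrised by a
Grassmannian $T$ over $K$. A general one meets $\Gr(2,5)$ in a smooth curve.
Away from $\ell$ this is Bertini's theorem. At the two points of
$\ell\cap\Gr(2,5)$ it holds because the linear forms vanishing on $\ell$ span
the cotangent space of $\Gr(2,5)$. The curve is geometrically connected of
degree five, and it has genus one by adjunction.

The generic curve of this family thus carries divisors of degrees five and two
over $K(T)$. By the Riemann--Roch theorem it has a $K(T)$-point. Since $T$ is
smooth and the family is proper over $T$, repeated use of the valuative
criterion specialises this point to a $K$-point of the fibre over $\Pi$.
\end{proof}

We recall the usual coordinates on $M_7$; see Mukai \cite[Section~1]{mukai7}.
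Let $E=K^5$ and $S=K\oplus\Lambda^2E\oplus\Lambda^4E$. Then $M_7\subset\PP(S)$
is the closure of the set of points $[1:\alpha:\frac12\alpha\wedge\alpha]$. In
coordinates $[z:\alpha:\beta]$ it has equations
\[
 2z\beta=\alpha\wedge\alpha,\qquad \beta\,\lrcorner\,\alpha=0,
\]
where we identify $\Lambda^4E$ with $E^\vee$ in the second equation. The
embedded tangent space at $[1:0:0]$ is $\{\beta=0\}$, and it meets $M_7$ in the
cone $\{\alpha\wedge\alpha=0\}$. The group $\Spin_{10}(K)$ acts transitively on
$M_7(K)$. Hence, for every $p\in M_7(K)$, the embedded tangent space
$T_p\cong\PP^{10}_K$ meets $M_7$ in a cone with vertex $p$ over the split
Grassmannian $\Gr(2,5)$.

\begin{proof}[Proof of Theorem~\ref{thm:spinor}]
Let $L\subset S$ have dimension ten, and suppose that $\PP(L)\cap M_7$ has no
$K$-point. Choose a hyperplane $E'\subset E$ and put
\[
 S'=K\oplus\Lambda^2E'\oplus\Lambda^4E'.
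\]
On this eight-dimensional space, $Q=2z\beta-\alpha\wedge\alpha$ is a hyperbolic
quadratic form. The quadric $\{Q=0\}\subset\PP(S')$ is contained in $M_7$.

Choose a two-dimensional subspace $P\subset L\cap S'$. By our assumption, $Q$
is anisotropic on $P$. Thus $\PP(P)$ meets the quadric in a closed point of
degree two, with geometric points $x,x'$. The orthogonal complement of $P$ in
$S'$ has dimension six, so it has nonzero intersection with a
four-dimensional totally isotropic subspace. We obtain a $K$-point $p$ of the
quadric which is orthogonal to $P$. The lines joining $p$ to $x$ and to $x'$
lie on the quadric, and hence on $M_7$. In particular, $\PP(P)\subset T_p$.

The linear space $\PP(L)\cap T_p$ has dimension at least $9+10-15=4$. Choose a
subspace $\Pi\cong\PP^4_K$ of it which contains $\PP(P)$. Our assumption gives
$p\notin\Pi$. Projection from $p$ therefore identifies $\Pi\cap M_7$ with the
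section of $\Gr(2,5)$ by a four-dimensional linear space. This section contains
a closed point of degree two, so it has a $K$-point by
Lemma~\ref{lem:quintic}. This is a contradiction.
\end{proof}

\subsection{Genus eight and genus nine}

We return to a number field $k$.

\begin{proposition}\label{prop:eight}
A Mukai variety $X$ of genus $8$ and dimension six over $k$ satisfies the
Hasse principle.
\end{proposition}

\begin{proof}
Suppose that $X(\A_k)\ne\varnothing$, and let $M$ and $D$ be as in
Lemma~\ref{lem:split}(3). Then $X$ is cut out in $M$ by two linear forms. If
$D$ is split, then $M=\Gr(2,6)$ contains a linear space $\PP^4_k$, which meets
$X$ in a $k$-point. We may thus assume that $D$ is a division algebra.

Let $\Omega\subset\PP(D^3)=\PP^{11}_k$ be the open set of points $[x]$ for
which the module $xD$ has dimension four. It contains every $k$-point of
$\PP^{11}$. The morphism
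\[
 \tau:\Omega\longrightarrow M,\qquad [x]\longmapsto xD,
\]
is surjective, and it identifies $\Omega$ with an open subset of the
projectivisation of the tautological bundle of rank four. Over $\kb$, we may
view $x$ as a pair of vectors $u,u'\in\kb^{\,6}$, and then
$\tau([x])=[u\wedge u']$. Hence the complement of $\Omega$ has codimension
five, and $\tau^*\cO(1)\cong\cO(2)$.

The two equations of $X$ therefore pull back to independent quadratic forms
$q_1,q_2$ in twelve variables over $k$. Let
$Z=\{q_1=q_2=0\}\subset\PP^{11}_k$. Its open subset
$Z\cap\Omega=\tau^{-1}(X)$ is smooth and has points over every completion of
$k$. It suffices to prove that $Z(k)\ne\varnothing$.

This is clear if $q_1$ and $q_2$ have a nonzero common kernel, so assume that
they do not. Over $\kb$, each nonzero member of their pencil has the shape
$\omega(u,u')$ for a nonzero alternating form $\omega$, and so has rank $4$,
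$8$ or $12$. In particular, $q_1$ and $q_2$ have no common factor. They cannot
both have rank four, since their kernels would then meet. By
\cite[Lemma~1.11]{css}, these rank conditions imply that $Z$ is a
geometrically integral complete intersection. It is not a cone. According to
\cite[Theorem~A]{css}, such an intersection of two quadrics in $\PP^N_k$, with
$N\geq8$, has a $k$-point whenever it has smooth points over all completions.
This completes the proof.
\end{proof}

\begin{proposition}\label{prop:nine}
A Mukai variety $X$ of genus $9$ and dimension four over $k$ has property
\textup{(BM)}.
\end{proposition}

\begin{proof}
We may suppose that $X(\A_k)\ne\varnothing$. By Lemma~\ref{lem:split}, the
variety $X$ is cut out in $\LGr(3,V)\subset\PP(\Lambda^3V)$ by two linear forms
over $k$, where $V$ is now a symplectic space of dimension six. Consider the
incidence variety
\[
 I=\{(U,[v])\in X\times\PP(V):v\in U\}.
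\]
It is the projectivisation of a vector bundle of rank three on $X$, so it
suffices to show that $I$ has property (BM).

Take $B=\PP(V)$, and let $\cN$ be the bundle of rank four whose fibre at $[v]$
is $v^\perp/\langle v\rangle$. It carries a symplectic form with values in
$\cO_B$. Thus both $\cN$ and $\Lambda^2_0\cN=\ker(\Lambda^2\cN\to\cO_B)$ have
trivial determinant. Put
\[
 \cF=\cO_B(-1)\otimes\Lambda^2_0\cN,\qquad \cG=\cO_B^{\oplus2},\qquad
 \cL=\cO_B(-2)\otimes\Lambda^4\cN,
\]
and define $q(v\otimes\eta)=v^{\otimes2}\otimes(\eta\wedge\eta)$. The relative
quadric $\{q=0\}\subset\PP(\cF)$ parametrises the Lagrangian planes in the
fibres of $\cN$, or equivalently the Lagrangian subspaces of $V$ containing
$v$. Their Pl\"ucker coordinates are given by the embedding
\[
 \cF\longrightarrow\Lambda^3V\otimes\cO_B,\qquad
 v\otimes\eta\longmapsto v\wedge\eta.
\]
Composing this with the two equations of $X$ gives a map $\varphi:\cF\to\cG$,
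and $I$ is the subscheme $\{\varphi=q=0\}$ of $\PP(\cF)$.

The fibre of $I\to B$ over $b$ is the zero scheme of $q$ in
$\PP(\ker\varphi_b)$. It is nonempty, because $\dim\ker\varphi_b\geq3$. Since
$I$ is smooth of dimension six, the general fibre is a smooth curve. This
forces $\ker\varphi_b$ to have dimension three and $q$ to be nonsingular on it.
Thus $B^\circ$ is nonempty and $Y$ is a dense open subset of $I$. Finally,
$\cF$, $\cG$ and $\cL$ have degrees $-5$, $0$ and $-2$ on a line, so
$\delta=10-6=4$. The result follows from Proposition~\ref{prop:conic}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:mukai} and Corollary~\ref{cor:rational}]
By Lemmas~\ref{lem:brauer} and~\ref{lem:induction}, it is enough to establish
property (BM) when $(g,n)$ is $(7,4)$, $(8,6)$, $(9,4)$ or $(10,4)$. The third
case is Proposition~\ref{prop:nine}.

In the other cases, suppose that $X(\A_k)\ne\varnothing$. We claim that
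$X(k)\ne\varnothing$. For $g=8$ this is Proposition~\ref{prop:eight}. For $g=7$
and $g=10$, Lemma~\ref{lem:split} shows that $X$ is a linear section of the
split variety $M_g$. When $g=7$, the claim is then Theorem~\ref{thm:spinor}.
When $g=10$, the variety $X$ is a hyperplane section. The one-dimensional
Schubert variety in $M_{10}$ is a line over $k$, and it meets $X$ in a
$k$-point.

In each of these three cases $X$ is $k$-rational by \cite[Theorem~1.2]{kp}, and
hence satisfies weak approximation. This proves the theorem. The corollary
follows by another application of \cite[Theorem~1.2]{kp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seven}]
A smooth projective $k$-rational variety has points over every completion.
Conversely, suppose that $X$ has a point at every real place. Let $X\subset M$
be as in Lemma~\ref{lem:descent}, with twisting class $c\in H^1(k,G)$. The
obstruction in $\Br(k)$ to descending the hyperplane class of $M$ equals the
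corresponding obstruction for $X$, which is zero by hypothesis. The centre
$\mu_4$ of $\Spin_{10}$ acts faithfully on $S$ by scalars. Up to sign, the
obstruction is therefore the image of $c$ in $H^2(k,\mu_4)\subset\Br(k)$. Hence
$c$ lifts to $H^1(k,\Spin_{10})$.

It follows that $M$ is a component of the variety of maximal isotropic
subspaces of a quadratic form in ten variables, whose discriminant and Hasse
invariant are those of the hyperbolic form. Such a form is hyperbolic at every
finite place. It is also hyperbolic at every real place, since $M$ has a point
there. By the Hasse--Minkowski theorem it is hyperbolic over $k$. Thus
$M\cong M_7$, and Theorem~\ref{thm:spinor} gives a $k$-point on $X$. We conclude
by \cite[Theorem~1.2]{kp}.
\end{proof}

\begin{remark}\label{rem:eight}
Let $g=8$ and $n\in\{4,5\}$, and suppose that $X(\A_k)\ne\varnothing$. If the
algebra $D$ in Lemma~\ref{lem:split}(3) is split, then $X$ meets a linear space
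$\PP^4_k\subset\Gr(2,6)$ in a $k$-point, and so it is $k$-rational. If $D$ is a
division algebra, then a $k$-point of $X$ amounts to a nontrivial common zero
of $8-n$ hermitian forms in three variables over $D$. We have not proved the
Hasse principle for these systems of three or four forms.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bkm} A. Bayer, A. Kuznetsov and E. Macr\`i,
Mukai models of Fano varieties. arXiv:2501.16157.

\bibitem{bmp} V. Benedetti, L. Manivel and N. Perrin,
Quantum cohomology and irrationality of Gushel--Mukai fourfolds.
arXiv:2603.17487.

\bibitem{nodal} M. Bernardara, E. Fatighenti, G. Kapustka, M. Kapustka,
L. Manivel, G. Mongardi and F. Tanturri, Even nodal surfaces of K3 type.
arXiv:2402.08528.

\bibitem{bfmt} M. Bernardara, E. Fatighenti, L. Manivel and F. Tanturri,
Fano fourfolds of K3 type. arXiv:2111.13030.

\bibitem{bms} T. D. Browning, L. Matthiesen and A. N. Skorobogatov,
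Rational points on pencils of conics and quadrics with many degenerate
fibers. \emph{Ann. of Math.} \textbf{180} (2014), 381--402.

\bibitem{ct4} J.-L. Colliot-Th\'el\`ene,
Surfaces rationnelles fibr\'ees en coniques de degr\'e $4$.
\emph{S\'eminaire de th\'eorie des nombres, Paris 1988--1989}, 43--55,
Progr. Math. \textbf{91}, Birkh\"auser, 1990.

\bibitem{bud} J.-L. Colliot-Th\'el\`ene, Points rationnels sur les fibrations.
\emph{Higher dimensional varieties and rational points (Budapest, 2001)},
171--221, Springer, 2003.

\bibitem{cps} J.-L. Colliot-Th\'el\`ene, A. P\'al and A. N. Skorobogatov,
Pathologies of the Brauer--Manin obstruction.
\emph{Math. Z.} \textbf{282} (2016), 799--817.

\bibitem{css} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer,
Intersections of two quadrics and Ch\^atelet surfaces, I and II.
\emph{J. reine angew. Math.} \textbf{373} (1987), 37--107;
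\textbf{374} (1987), 72--168.

\bibitem{dk1} O. Debarre and A. Kuznetsov,
Gushel--Mukai varieties: classification and birationalities.
\emph{Algebr. Geom.} \textbf{5} (2018), 15--76.

\bibitem{dk2} O. Debarre and A. Kuznetsov,
Gushel--Mukai varieties: linear spaces and periods.
\emph{Kyoto J. Math.} \textbf{59} (2019), 897--953.

\bibitem{demazure} M. Demazure,
Automorphismes et d\'eformations des vari\'et\'es de Borel.
\emph{Invent. Math.} \textbf{39} (1977), 179--186.

\bibitem{ghs} T. Graber, J. Harris and J. Starr,
Families of rationally connected varieties.
\emph{J. Amer. Math. Soc.} \textbf{16} (2003), 57--67.

\bibitem{harari} D. Harari, M\'ethode des fibrations et obstruction de Manin.
\emph{Duke Math. J.} \textbf{75} (1994), 221--260.

\bibitem{harder} G. Harder,
Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen.
\emph{Jber. Deutsch. Math.-Verein.} \textbf{70} (1968), 182--216.

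\bibitem{im} A. Iliev and D. Markushevich,
Elliptic curves and rank-$2$ vector bundles on the prime Fano threefold of
genus $7$. arXiv:math/0209094.

\bibitem{iktt} T. Ito, A. Kanemitsu, T. Takamatsu and Y. Tanaka,
Arithmetic finiteness of Mukai varieties of genus $7$. arXiv:2409.20046.

\bibitem{kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem{kp} A. Kuznetsov and Yu. Prokhorov,
Rationality of Mukai varieties over non-closed fields. arXiv:2003.10761.

\bibitem{mukai} S. Mukai,
Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$.
\emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{86} (1989), 3000--3002.

\bibitem{mukai7} S. Mukai, Curves and symmetric spaces, I.
\emph{Amer. J. Math.} \textbf{117} (1995), 1627--1644.

\bibitem{sal} P. Salberger, Some new Hasse principles for conic bundle surfaces.
\emph{S\'eminaire de th\'eorie des nombres, Paris 1987--88}, 283--305,
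Progr. Math. \textbf{81}, Birkh\"auser, 1990.

\bibitem{ss} P. Salberger and A. N. Skorobogatov,
Weak approximation for surfaces defined by two quadratic forms.
\emph{Duke Math. J.} \textbf{63} (1991), 517--536.

\bibitem{sd} H. P. F. Swinnerton-Dyer,
Rational points on del Pezzo surfaces of degree $5$.
\emph{Algebraic geometry, Oslo 1970}, 287--290, Wolters-Noordhoff, 1972.

\end{thebibliography}

\end{document}
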